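# Positivity of motivic Chern classes of Schubert cells, and the χ_y-genus of Brill–Noether varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove, for every flag variety G/P, the conjecture of Fehér–Rimányi–Weber that motivic Chern classes of Schubert cells are positive in shifted variables. This implies the Aluffi–Mihalcea conjecture on equivariant Chern–Schwartz–MacPherson (CSM) classes. We disprove the companion positivity conjecture in the unshifted variables. We prove positivity of the structure constants of equivariant motivic Segre classes on every G/P. Finally, we answer two questions of Anderson–Chen–Tarasca by computing the Hirzebruch classes of all Brill–Noether loci of a general twice-marked curve.

## 1. Introduction

The motivic classes of degeneracy loci studied in [ACT] are determined by universal classes, those of Schubert cells. We study the signs of these classes and of their products, and then return to curves.

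Let $G$ be a complex adjoint semisimple group, with opposite Borel subgroups $B,B^-$ and torus $T=B\cap B^-$. The roots of $B$ are positive, $\alpha_1,\dots,\alpha_r$ are the simple roots, and $Q_+=\sum\mathbb N\alpha_i$. Let $X=G/P$ with $P\supset B$. For a minimal coset representative $w$, put $X_w^\circ=BwP/P$ and $X^w_\circ=B^-wP/P$. Let $\mathcal O_w\in K_T(X)$ be the class of the structure sheaf of $X_w=\overline{X_w^\circ}$. Throughout,
$$q=-y.$$
Write $MC_y$ for the equivariant motivic Chern class [BSY, AMSS2], and $S^u=MC_y(X^u_\circ)/\lambda_y\Omega_X$ for the motivic Segre class. Define
$$MC_y(X_w^\circ)=\sum_u c_{u,w}\,\mathcal O_u,\qquad S^uS^v=\sum_w n_{uv}^w\,S^w .$$

### 1.1. Schubert expansions

There are three positivity conjectures, which in our conventions read as follows.

1. The Schubert coefficients of $c^T_{SM}(X_w^\circ)$ lie in $\mathbb N[\alpha_1,\dots,\alpha_r]$ (Aluffi–Mihalcea [AM]).
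2. In type A, $(-1)^{\ell(u)}c_{u,w}$ is positive in the variables $-1-y$ and $e^{-\alpha_i}-1$ (Fehér–Rimányi–Weber [FRW, §6.3]).
3. On $G/B$, $(-1)^{\ell(w)-\ell(u)}c_{u,w}$ is positive in the variables $y$ and $e^{-\alpha_i}$. This is [FRW, §6.1] in type A, and is due to Aluffi–Mihalcea–Schürmann–Su in general ([AMSS2, Conjecture 1], [AMSS3, Conjecture 5]).

The best previous result I know is the non-equivariant case of (1). It was proved by Huh for Grassmannians [Hu] and in [AMSS1] for all $G/P$. We settle all three conjectures.

**Theorem A.** *For every $G/P$ and all $u,w$,*
$$(-1)^{\ell(u)}c_{u,w}\in\mathbb N[\,q-1,\ e^{-\alpha_1}-1,\dots,e^{-\alpha_r}-1\,].$$
*Conjectures (1) and (2) hold for every $G/P$.*

**Theorem B.** *On $G/B$, setting all $e^{-\alpha_i}=0$ in $c_{u,w}$ gives the Kazhdan–Lusztig $R$-polynomial $R_{u,w}(q)$. Conjecture (3) is false for complete flags in $\mathbb C^6$.*

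### 1.2. Products

Positivity of Schubert structure constants is due to Graham in equivariant cohomology [Gr], Brion in K-theory [Br], and Anderson–Griffeth–Miller in equivariant K-theory [AGM].

For Segre classes, Knutson and Zinn-Justin [KZJ] gave positive puzzle rules on $d$-step flag varieties of type A, equivariantly for $d\le2$ and non-equivariantly for $d\le3$. Schürmann–Simpson–Wang [SSW] proved the sign rule for all $G/P$ in non-equivariant cohomology.

The rational function $n_{uv}^w$ expands as a power series over $\mathbb Q(q)$ in the variables
$$\sigma_i=\frac{e^{\alpha_i}-1}{q-e^{\alpha_i}}.$$

**Theorem C.** *For every $G/P$,*
$$(-1)^{\ell(w)-\ell(u)-\ell(v)}\,n_{uv}^w\in\mathbb N[q][[\sigma_1,\dots,\sigma_r]].$$
*The coefficient of $\sigma^m$ has degree at most $|m|+\ell(w)-\ell(u)-\ell(v)$ in $q$.*

At $q=0$ we have $\sigma_i=e^{-\alpha_i}-1$, and this is the theorem of [AGM] for boundary ideal sheaves. Setting $\sigma=0$ and then $q=1$ gives the sign rule of [SSW].

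### 1.3. Brill–Noether varieties

Topological Euler characteristics of classical Brill–Noether varieties were computed in [PP], and holomorphic Euler characteristics of two-pointed ones in [ACT2]. The paper [ACT] gives a recursion for the Hirzebruch class $T_y$ in the one-pointed case. It asks for the two-pointed case, and for tableau formulas for $\chi_y$.

For a finitary permutation $w$ of $\mathbb Z$, put $r_w(a,b)=\#\{k\le a: w(k)\ge b\}$. Let $s_i$ exchange $i$ and $i+1$. On functions of $w$, define $\mathsf G=\sum_i\mathsf G_i$ by
$$(\mathsf G_if)(w)=\begin{cases}f(ws_i)-f(w),&w(i)<w(i+1),\\ q\,(f(ws_i)-f(w)),&w(i)>w(i+1).\end{cases}$$
This is the generator of the multi-species asymmetric exclusion process.

Fix a $\mathbb Z[q]$-valued function $\Phi$ of finitely many integers $r(a,b)$. Substituting $r=r_w$ gives a function $f(w)$. Substituting $r(a,b)=h^0(L(ap_1-bp_2))$ gives a constructible function $\varphi$ on $\operatorname{Pic}^g(C)$, for a twice-marked curve $(C,p_1,p_2)$ of genus $g$. Put $T_y(\varphi)=\sum_c c\,T_y(\varphi^{-1}(c)\to\operatorname{Pic}^g)$.

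**Theorem D.** *For general $(C,p_1,p_2)$, with theta class $\theta$,*
$$T_y(\varphi)=\sum_{k=0}^g(\mathsf G^kf)(\mathrm{id})\,\frac{\theta^k}{k!}\quad\text{in } H^*(\operatorname{Pic}^gC,\mathbb Q)[y].$$
*In particular $\chi_y(\varphi)=(\mathsf G^gf)(\mathrm{id})$.*

A tableau formula follows in §6.

**Scope.** The non-equivariant specialization of (3) and the log-concavity conjectures of [FRW, AMSS3] are not settled here. Theorem A uses a vanishing theorem of Davis and Vilonen, stated in §3.2. Theorems C and D and the counterexample do not depend on it.

## 2. Pairs

A *pair over* a smooth projective variety $X$ is a map $\pi:Z\to X$ from a smooth projective variety, together with a simple normal crossing divisor $D\subset Z$. If the components of $D$ are divided into two groups, $D=D_*+D_!$, put
$$mc(Z;D_*,D_!)=\pi_*\big(\lambda_y\Omega_Z(\log D)\otimes\mathcal O(-D_!)\big).$$
Residue sequences and inclusion–exclusion give $mc(Z;0,D)=MC_y(Z\setminus D\to X)$, also equivariantly. Degeneration of the logarithmic Hodge–de Rham spectral sequence [EV] gives
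$$H^{k-p}\big(Z,\Omega^p_Z(\log D)(-D_!)\big)=\operatorname{gr}_F^pH^k(Z\setminus D_*,\,D_!\setminus D_*).\tag{2.1}$$

Two pairs are *transversal* if all their strata, including the open ones, map transversally to $X$. In that case $Y=Z\times_XZ'$ is a pair, with the sum of the pulled-back divisors. Let $E_Y,E,E'$ be the logarithmic tangent bundles of $Y,Z,Z'$. Omitting pullbacks, we have an exact sequence on $Y$:
$$0\to E_Y\to E\oplus E'\to\mathcal T_X\to0.\tag{2.2}$$
Base change therefore gives
$$mc(Y)=mc(Z)\,mc(Z')/\lambda_y\Omega_X.\tag{2.3}$$

Return to $X=G/P$, and write $\mathcal B=G/B$. A reduced word for $w$ gives the $B$-equivariant Bott–Samelson pair $(Z_w,D_w)$, with maps $Z_w\to\mathcal B\to X$. The complement of $D_w$ is the full preimage of $X_w^\circ$, and it maps isomorphically onto this cell. Translating a Bott–Samelson pair by $w_0$ gives a $B^-$-equivariant pair $(Z^u,D^u)$ with the same properties for $X^u_\circ$.

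Since $\mathfrak b+\mathfrak b^-=\mathfrak g$, every $B$-equivariant pair is transversal to every $B^-$-equivariant pair. Put
$$Y=Z_w\times_XZ^u,\qquad D=D_w+D^u,\qquad A_w=mc(Z_w;D_w,0).$$
The variety $Y$ is empty or has pure dimension $\ell(w)-\ell(u)$.

**Lemma 2.1** (known; compare [AMSS2]). $\chi(X,A_wS^u)=\delta_{uw}$.

*Proof.* For $u=w$, $Y$ is a point. In general, (2.1) and (2.3) compute the left side from $H^*(X_w^\circ,j_!\mathbb C)$, where $j$ is the inclusion of $X_w^\circ\cap X^u_\circ$. A cocharacter of $T$ contracts $X_w^\circ$ to $w$, so this cohomology is the stalk of $j_!\mathbb C$ at $w$. That stalk vanishes for $u\neq w$. ∎

Schubert varieties have rational singularities, so $A_w|_{y=0}=\mathcal O_w$. Hence the classes $S^u|_{y=0}$ are dual to the classes $\mathcal O_u$. From now on $E=\mathcal T_{Z_w}(-\log D_w)$. We obtain
$$c_{u,w}=\chi\big(Y,\lambda_yE^*\otimes\mathcal O(-D)\big).$$
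Let a bar send $e^\mu$ to $e^{-\mu}$ and fix $y$. By Serre duality,
$$\bar c_{u,w}=(-1)^{\ell(w)-\ell(u)}\,\chi\big(Y,\ \lambda_yE\otimes\omega_Y(D)\big).\tag{2.4}$$

We also need the standard description of the fixed points of $Z_w$. For the word $s_{i_1}\cdots s_{i_\ell}$, they are the sequences $v_0=\mathrm{id},v_1,\dots,v_\ell$ with $v_j\in\{v_{j-1},v_{j-1}s_{i_j}\}$. The tangent weights are $\beta_j=-v_j\alpha_{i_j}$. Call step $j$ a *stay* if $v_j=v_{j-1}$. The point lies on the $j$-th boundary divisor exactly when step $j$ is a stay. So the $j$-th weight of $E$ is $0$ at a stay, and $\beta_j$ otherwise.

At a step that is not a stay, the character of $\mathcal T_{v_j}\mathcal B-\mathcal T_{v_{j-1}}\mathcal B$ is $e^{\beta_j}-e^{-\beta_j}$. Summing over $j$ gives, at every fixed point,
$$\mathcal T_{\mathcal B}=\mathfrak n^-+E-E^*.\tag{2.5}$$

## 3. Proof of Theorem A

We realize $(-1)^{\ell(u)}\bar c_{u,w}$ as the K-polynomial of a graded module, and then bound the degrees of its syzygies.

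### 3.1. A positivity lemma for free resolutions

The following argument is in the spirit of the Eisenbud–Schreyer pairing between resolutions and sheaf cohomology.

**Lemma 3.1.** *Grade $\mathbb C[x_1,\dots,x_N]$ by $\deg x_j=-b_j$, where $b_j\in\mathbb N^k\setminus\{0\}$. Let $M$ be a finitely generated graded module whose Betti numbers $\beta_{i,a}=\dim\operatorname{Tor}_i(M,\mathbb C)_a$ vanish unless $a\in\mathbb N^k$. Then*
$$K(M):=\sum_{i,a}(-1)^i\beta_{i,a}z^a\ \in\ \mathbb N[z_1-1,\dots,z_k-1].$$

*Proof.* Fix $n\in\mathbb N^k$ and let $\mathbb P=\prod_j\mathbb P^{n_j}$. On the total space $\mathcal V$ of $\bigoplus_j\mathcal O(b_j)$, regard $x_j$ as the tautological section of $\mathcal O(b_j)$. The minimal resolution of $M$ becomes a complex with terms $\bigoplus_a\mathcal O(a)^{\beta_{i,a}}$. Locally on $\mathbb P$ it is a flat pullback of the original resolution, so it resolves a coherent sheaf.

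The bundles $\mathcal O(b_j)$ are globally generated. Thus the evaluation map $\mathbb P\times H^0(\mathbb P,\mathcal V)\to\mathcal V$ is smooth. By generic flatness, pulling the complex back along a general section gives a resolution of a coherent sheaf $\mathcal F$ on $\mathbb P$.

For $a\in\mathbb N^k$, the bundle $\mathcal O(a-n)$ has no higher cohomology, and $h^0(\mathcal O(a-n))=\prod_j\binom{a_j}{n_j}$. Therefore $\mathcal F(-n)$ has no higher cohomology, and
$$0\le h^0(\mathcal F(-n))=\sum_{i,a}(-1)^i\beta_{i,a}\prod_j\binom{a_j}{n_j}.$$
The right side is the coefficient of $\prod_j(z_j-1)^{n_j}$ in $K(M)$. ∎

### 3.2. Vanishing

Write $Y=Z_w\times_{\mathcal B}Z'$, where $Z'=Z^u\times_X\mathcal B$ is a $B^-$-equivariant pair over $\mathcal B$. Let $\pi:Y\to\mathcal B$ be the projection, and let $\mathcal T=\pi^*\mathcal T_{\mathcal B}$. Sequence (2.2) becomes
$$0\to E_Y\to E\oplus E'\to\mathcal T\to0.\tag{3.1}$$
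Let $L$ be the ample line bundle on $\mathcal B$ with $L^2\cong\omega_{\mathcal B}^{-1}$, linearized with weight $0$ at the base point. Put $\mathcal L=\omega_Y(D)\otimes\pi^*L$.

For a bundle map $V\to\mathcal T$, let
$$C_m(V)=\big[\wedge^mV\to\wedge^{m-1}V\otimes\mathcal T\to\cdots\to\operatorname{Sym}^m\mathcal T\big],$$
placed in degrees $-m,\dots,0$. This is the $m$-th symmetric power of the complex $[V\to\mathcal T]$.

We use the following case of [DV, Theorem 1.3].

> **Theorem (Davis–Vilonen).** Let $(\mathcal M,F)$ be the filtered right $\mathcal D$-module underlying a mixed Hodge module on $G/B$, and let $L$ be an ample line bundle. Then $H^i(G/B,F_p\mathcal M\otimes L)=0$ for all $i>0$ and all $p$.

The same vanishing follows for $\operatorname{gr}^F_p\mathcal M\otimes L$. Our $L$ corresponds to their dominant parameter $\lambda=0$.

**Lemma 3.2.** $\mathbb H^i(Y,\mathcal L\otimes C_m(E))=0$ *for all $i\ne0$ and all $m$.*

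*Proof.* The variety $Y\setminus D\cong X_w^\circ\cap X^u_\circ$ is smooth and affine, and $\pi$ embeds it in $\mathcal B$. So the $*$-direct image of its constant Hodge module is a single mixed Hodge module $\mathcal M$.

Saito's logarithmic resolution of $\omega_Y(*D)$ and strictness of projective direct images [Sa, §3.11 and Theorem 2.14] give
$$\operatorname{gr}^F_{m-\dim Y}\mathcal M\simeq R\pi_*\big(\omega_Y(D)\otimes C_m(E_Y)\big).$$
By the Davis–Vilonen theorem, the lemma holds with $E_Y$ in place of $E$.

By (3.1), the diagonal map
$$[E_Y\to\mathcal T]\longrightarrow[E\to\mathcal T]\oplus[E'\to\mathcal T]$$
is injective with cokernel $[\mathcal T\xrightarrow{\sim}\mathcal T]$. It is therefore a quasi-isomorphism. In characteristic zero we may take symmetric powers, obtaining
$$C_m(E_Y)\simeq\bigoplus_{a+b=m}C_a(E)\otimes C_b(E').$$
The summand with $b=0$ is $C_m(E)$. ∎

### 3.3. The module

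The action map $\mathfrak n^-\to H^0(Y,\mathcal T)$ makes
$$M=\bigoplus_{m\ge0}M_m,\qquad M_m=\mathbb H^0(Y,\mathcal L\otimes C_m(E)),$$
a $T$-equivariant graded module over $\operatorname{Sym}\mathfrak n^-$.

The group $B$ preserves $D_w$, so $\mathfrak b\to\mathcal T$ factors through $E$. Since $\mathfrak g$ generates $\mathcal T$, the map $\mathfrak n^-\oplus E\to\mathcal T$ is surjective. Its kernel $N$ is a bundle of rank $\ell=\ell(w)$, and $C_m(\mathfrak n^-\oplus E)\simeq\wedge^mN[m]$.

On the other hand, $C_m(\mathfrak n^-\oplus E)$ is the total complex of the complexes $\wedge^j\mathfrak n^-\otimes C_{m-j}(E)[j]$. After twisting by $\mathcal L$, Lemma 3.2 identifies its hypercohomology with the Koszul homology of $M$. Thus
$$\operatorname{Tor}_i(M,\mathbb C)_m=H^{m-i}(Y,\mathcal L\otimes\wedge^mN).\tag{3.2}$$
In particular these groups vanish for $m>\ell$, and $M$ is finitely generated.

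By (2.5), $N$ has the same weights as $E^*$ at each fixed point. Taking determinants in (2.5) shows that $\pi^*L$ has the same weight as $\det E$. Hence
$$\mathcal L\otimes\wedge^mN\ \text{ and }\ \omega_Y(D)\otimes\wedge^{\ell-m}E\ \text{ have the same fixed-point weights.}\tag{3.3}$$

Give a vector of weight $\mu$ in $M_m$ the multidegree $q^{\ell-m}e^\mu$. The variables then have multidegrees $q^{-1}e^{-\alpha}$, with $\alpha>0$. By (3.2), (3.3), localization and (2.4),
$$K(M)=\sum_m(-1)^mq^{\ell-m}\chi\big(Y,\omega_Y(D)\otimes\wedge^{\ell-m}E\big)=(-1)^{\ell(u)}\,\bar c_{u,w}.\tag{3.4}$$

### 3.4. The weights

The variety $Y\subset Z_w\times Z^u$ has finitely many fixed points, and all its tangent weights are roots. If the weights of a representation $V$ are roots or zero, write $V=V^-\oplus V^0\oplus V^+$ according to their signs. Let $|V|$ denote the sum of the weights. At a fixed point $z$, put
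$$\mu_z=\big(|E_z^-|-|E_{Y,z}^-|\big)+\big(|\mathcal T_z^+Y|-|E_{Y,z}^+|\big).\tag{3.5}$$

Both brackets lie in $Q_+$. The second is the sum of the positive normal weights of the boundary divisors through $z$.

For the first, the map $\mathfrak n^-\to\mathcal T_z$ has image $\mathcal T_z^-$ and factors through $E'_z$. So $E'^-_z\to\mathcal T^-_z$ is onto. By (3.1), $E^-_{Y,z}\to E_z^-$ is also onto, with an isomorphic kernel. The first bracket is minus the sum of the weights of this kernel.

**Lemma 3.3.** *All weights of $H^*(Y,\mathcal L\otimes\wedge^mN)$ lie in $Q_+$.*

*Proof.* Filter $Y$ by the Białynicki-Birula cells with tangent spaces $\mathcal T_z^-Y$. The local cohomology of an equivariant bundle $V$ along the cell of $z$ has the character of
$$V_z\otimes\det\mathcal T_z^+Y\otimes\operatorname{Sym}\mathcal T_z^+Y\otimes\operatorname{Sym}(\mathcal T_z^-Y)^*.$$
For $V=\mathcal L\otimes\wedge^mN$, (3.3) shows that the weights of $V_z$ lie in $|E_z^-|-|E_{Y,z}|+Q_+$. So the weights of the local cohomology lie in $\mu_z+Q_+\subset Q_+$. Every weight of $H^*(Y,V)$ occurs in one of these local cohomology groups. ∎

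By (3.2) and Lemma 3.3, Lemma 3.1 applies to $M$ with $z=(q,e^{\alpha_1},\dots,e^{\alpha_r})$. Together with (3.4), this proves the displayed assertion of Theorem A, and hence conjecture (2).

### 3.5. CSM classes

We extract the leading term, as in [AMSS3]. Put $q=1+\hbar$, give $\hbar$ degree one, and apply the equivariant Chern character. If $x_j$ are the Chern roots of $E$, the lowest term of $\lambda_{-q}E^*$ is $\prod_j(x_j-\hbar)$. At $\hbar=-1$, its pushforward to $X$ is the pushforward of $c^T(E)$, which is $c^T_{SM}(X_w^\circ)$.

Let $\gamma_{u,w}(\alpha,t)$ be the coefficient of $[X_u]$ in this CSM class, homogenized by $t$ to degree $\ell(u)$. The class $\operatorname{ch}\mathcal O_u$ begins with $[X_u]$. Hence $c_{u,w}$ has no terms of degree below $\ell(u)$, and its term of degree $\ell(u)$ is $\gamma_{u,w}(\alpha,-\hbar)$.

By what we have proved, $(-1)^{\ell(u)}\gamma_{u,w}(\alpha,-\hbar)=\gamma_{u,w}(-\alpha,\hbar)$ has nonnegative coefficients in $\hbar$ and the $-\alpha_i$. This is conjecture (1). ∎

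## 4. Proof of Theorem B

Let $P=B$. Compute (2.4) by localization, and expand each term as a series in the $e^{\alpha_i}$. The lowest monomial contributed by $z$ to the Euler characteristic is
$$(-1)^{\dim\mathcal T_z^+Y}\,y^{\dim E_z^-}\,(1+y)^{\dim E_z^0}\,e^{\mu_z}.$$
So the constant term comes from the points where both brackets of (3.5) vanish.

The analogue of (2.5) for $Z^u$ is $\mathcal T_{\mathcal B}=\mathfrak n+E'-E'^*$. It gives $\mathcal T_z^-=E_z'^--(E_z'^+)^*$. Thus the first bracket vanishes exactly when $E'^+_z=0$. The second vanishes exactly when all boundary normal weights are negative.

On $Z^u$, these conditions say that all tangent weights are negative. This singles out the point over $u$. On $Z_w$, they then say that $v_\ell=u$ and that $v_js_{i_j}>v_j$ at every stay. These are Deodhar's distinguished subexpressions for $u$.

Suppose such a subexpression has $k$ steps that decrease length, and put $d=\ell(w)-\ell(u)$. Then $\dim E_z^-=k$ and $\dim E_z^0=d-2k$. Also $\dim\mathcal T_z^+Y=\dim E_z^+-\ell(u)=k$. The constant term of $c_{u,w}$ is therefore
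$$\sum_{\text{distinguished}}q^k(q-1)^{d-2k}.$$
This equals $R_{u,w}(q)$ by Deodhar's formula [De].

Conjecture (3) would now force the coefficients of every $R$-polynomial to alternate in sign. Boe [Bo] showed that they need not. For completeness we recompute a known example, $u=124356$ and $w=564312$, for which $d=12$.

Write $R_{u,w}(q)=q^{d/2}\widetilde R_{u,w}(t)$, with $t=q^{1/2}-q^{-1/2}$. For $ws<w$, the standard recursion is
$$\widetilde R_{u,w}=\begin{cases}\widetilde R_{us,ws},&us<u,\\ \widetilde R_{us,ws}+t\widetilde R_{u,ws},&us>u.\end{cases}$$
Applying it with $s=s_2,s_3,s_4,s_5,s_1,s_2,s_3,s_4$ gives $\widetilde R_{u,w}=t^2\sum_xa_x\widetilde R_{x,4312}$. The nonzero terms are:

| $x$ | $a_x$ | $\widetilde R_{x,4312}$ |
|---|---|---|
| 1234 | $t^5+2t^3$ | $t^5+2t^3$ |
| 1243, 2134 | $t^4+t^2$ | $t^4+t^2$ |
| 1324 | $t^4+2t^2$ | $t^4+t^2$ |
| 1342, 2314 | $t^3+t$ | $t^3+t$ |
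| 2143 | $t^3$ | $t^3$ |
| 4123 | $t^4+2t^2$ | $t^2$ |
| 4132, 4213 | $t^3+t$ | $t$ |
| 4312 | $t^2+1$ | $1$ |

Hence $\widetilde R_{u,w}=t^{12}+7t^{10}+15t^8+12t^6+5t^4+t^2$. In $R_{u,w}(-y)$ the coefficient of $y^0$ is $1$, while that of $y^6$ is
$$924-7\cdot252+15\cdot70-12\cdot20+5\cdot6-2=-2.$$
So $c_{u,w}$ has coefficients of both signs. ∎

## 5. Proof of Theorem C

We combine the mixing spaces of [An, AGM] with a twofold use of Artin vanishing, in the manner of Beilinson's basic lemma. Compare also [SSW].

By Lemma 2.1, $n_{uv}^w=\chi(X,A_wS^uS^v)$. The class $\lambda_y\Omega_X$ becomes invertible once its fixed-point restrictions are inverted. These are products of factors $1-qe^\alpha$, so $n_{uv}^w$ does expand in $\mathbb Q(q)[[\sigma]]$.

**Step 1: extracting a coefficient.** Fix $m\in\mathbb N^r$ and let $\mathbb P=\prod_i\mathbb P^{m_i}$. Take the principal $T$-bundle on $\mathbb P$ for which $e^{\alpha_i}$ induces the $i$-th bundle $\mathcal O(1)$. In each factor of positive dimension choose two distinct hyperplanes $H_i,H_i'$. Put $H=\sum H_i$, $H'=\sum H'_i$ and $\kappa=mc(\mathbb P;H,H')$. We claim that
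$$\chi(\mathbb P,\sigma^j\kappa)=(-1)^{|m|}\delta_{jm}.\tag{5.1}$$

It suffices to treat one factor $\mathbb P^m$ with $m\ge1$. Writing $x=[\mathcal O(-1)]$, we have
$$\sigma^j\kappa=(-1)^j(1-q)\,x\,(1-x)^j(1-qx)^{m-1-j}.$$
For $j<m$ this is a combination of $x,\dots,x^m$, which all have Euler characteristic zero. For $j=m$ it is $(-1)^m$ times the class of a point. For $j>m$ it vanishes. This proves (5.1).

**Step 2: transversality.** Use boldface for the bundles over $\mathbb P$ associated with $T$-varieties. Let $U$ be the unipotent radical of $B$, and let $\Gamma$ be the group of sections of $\mathbf U$. It acts on $\mathbf X$.

Positive roots give globally generated line bundles on $\mathbb P$. So $\Gamma$ is an affine space and $\Gamma\times\mathbb P\to\mathbf U$ is smooth. For each stratum $V$ of $Z^v$, the map $U\times V\to X$ is smooth, because $\mathfrak n+\mathfrak b^-=\mathfrak g$. Hence $\Gamma\times\mathbf V\to\mathbf X$ is smooth.

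By generic smoothness, for general $\gamma\in\Gamma$ the pair $\gamma\mathbf Z^v$ is transversal to $(\mathbf Y,\mathbf D+H+H')$. Let $\Sigma$ be their fibre product over $\mathbf X$, with
$$D_*=\mathbf D_w+H,\qquad D_!=\mathbf D^u+\gamma\mathbf D^v+H'.$$
It is empty or has pure dimension $d=|m|+\ell(w)-\ell(u)-\ell(v)$.

Since $\Gamma$ is an affine space, $\gamma$ acts trivially on $K(\mathbf X)$. So (2.3) and (5.1) give
$$\chi\big(mc(\Sigma;D_*,D_!)\big)=\chi(\mathbb P,n_{uv}^w\,\kappa)=(-1)^{|m|}\,[\sigma^m]\,n_{uv}^w.\tag{5.2}$$

**Step 3: concentration in one degree.** The open set $\Sigma^\circ=\Sigma\setminus(D_*\cup D_!)$ embeds in $\mathbf X$. The sets $\Sigma\setminus D_*$ and $\Sigma\setminus D_!$ are the full preimages of
$$\mathbf X_w^\circ|_{\mathbb P\setminus H}\qquad\text{and}\qquad(\mathbf X^u_\circ\cap\gamma\mathbf X^v_\circ)|_{\mathbb P\setminus H'},$$
respectively. Both of these varieties are affine.

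By properness, $\mathsf V^k=H^k(\Sigma\setminus D_*,D_!\setminus D_*)$ is the cohomology of the first affine variety with coefficients in the extension by zero of $\mathbb C_{\Sigma^\circ}$. This constructible sheaf has support of dimension at most $d$. Artin vanishing gives $\mathsf V^k=0$ for $k>d$.

The same argument applies with $D_*$ and $D_!$ exchanged. By Poincaré duality, or by Serre duality in (2.1), it gives $\mathsf V^k=0$ for $k<d$.

Now (2.1) and (5.2) yield
$$(-1)^{\ell(w)-\ell(u)-\ell(v)}\,[\sigma^m]\,n_{uv}^w=\sum_{p=0}^dq^p\dim\operatorname{gr}^p_F\mathsf V^d .$$
This proves both assertions. ∎

## 6. Proof of Theorem D

### 6.1. A localization formula

For a function $f$ on the Weyl group, put $S(f)=\sum_wf(w)S^w$ on $\mathcal B$. We need a form of the known Demazure–Lusztig, or $R$-matrix, recursion [AMSS2, KZJ]:
$$S(f)|_{vs_i}=S\big(f+b(v\alpha_i)\,\mathsf G_if\big)\big|_v,\qquad b(\beta)=\frac{1-e^{-\beta}}{1-qe^{-\beta}}.\tag{6.1}$$

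To check the normalization, let $p$ be the $i$-th $\mathbb P^1$-fibration of $\mathcal B$, and put $\Theta=\lambda_y(\Omega_p)\,p^*p_*-q$. Then $(\Theta-1)(\Theta+q)=0$. The Bott–Samelson construction gives $\Theta A_w=A_{ws_i}$ when $ws_i>w$. By Lemma 2.1, the adjoint of $\Theta-1$ therefore sends $S(f)$ to $S(\mathsf G_if)$.

On point classes, localization on a fibre of $p$ gives $(\Theta-1)[v]=b(v\alpha_i)^{-1}([vs_i]-[v])$. This proves (6.1). The initial condition is $S(f)|_{\mathrm{id}}=f(\mathrm{id})$.

### 6.2. The two flags

Suppose $\Phi$ involves only indices with $|a|,|b|\le K$. Then $\mathsf G_if=0$ for $|i|>K$. Nonadjacent $\mathsf G_i$ commute, so
$$\mathsf G_i\mathsf G^kf=0\qquad\text{for }|i|>K+k.\tag{6.2}$$
In particular $\mathsf G^kf$ is well defined.

Fix $n\ge K+2g$. The bundle on $\operatorname{Pic}^g$ with fibres $H^0(L(np_1+np_2))$ has rank $2n+1$. It carries two flags with ranks $g,\dots,2n+1$:
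$$F_a=H^0(L(ap_1+np_2)),\qquad F^b=H^0(L(np_1-bp_2)).$$
Their intersections are $F_a\cap F^b=H^0(L(ap_1-bp_2))$.

Pflueger [Pf, Theorem 1.1] proved that, for a general twice-marked curve, this pair of flags is versal. This means that the map from the frame bundle to the product of the two partial flag varieties is smooth. Motivic Segre classes commute with smooth pullback [BSY]. So the Segre class of $\varphi$ is pulled back from the universal class $S(f)$, for permutations of $[-n,n]$.

The Chern character of the universal class is a power series in the Chern classes of the graded pieces of the two flags. Normalize the Poincaré bundle at $p_1$. In both flags, the rank-one pieces then have $c_1=0$ in cohomology, and the rank-$g$ piece has Chern character $g-\theta$ (see [ACT, §7]).

We may therefore evaluate as if the two flags were equal. In other words, we evaluate $S(f)|_{w_0}$ at the torus weights $(0,\dots,0,-x_1,\dots,-x_g)$. The result is symmetric in the $x_j$, and we substitute
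$$\sum_jx_j=\theta,\qquad\sum_jx_j^k=0\quad(k\ge2).$$
Under this substitution, a symmetric form of degree $k\le g$ becomes $\theta^k/k!$ times its coefficient of $x_1\cdots x_k$. Indeed, among products of power sums of degree $k$, only $(\sum x_j)^k$ contains that monomial.

### 6.3. The computation

Choose a reduced word for $w_0$ that first moves the last $g$ letters, one at a time, past all the other letters, and then reverses each of the two blocks. Iterate (6.1). The operators from the end of the word act on $f$ first.

The block reversals act trivially. In one block $b(0)=0$, and in the other $\mathsf G_if=0$. Since $b(x)=x/(1-q)+O(x^2)$, the passage of the $j$-th letter contributes
$$1+\frac{x_j}{1-q}\sum_{i\in I_j}\mathsf G_i+O(x_j^2),\qquad I_j\supset[g-n,\,n-g].$$
By (6.2), the coefficient of $x_1\cdots x_k$ in $S(f)|_{w_0}$ is $(1-q)^{-k}(\mathsf G^kf)(\mathrm{id})$.

Finally, $\operatorname{Pic}^g$ has trivial tangent bundle. The identity $T_y=td_{(1+y)}\circ MC_y$ of [BSY] then says that the codimension-$k$ part of $T_y(\varphi)$ is $(1-q)^k$ times $\operatorname{ch}_k$ of the Segre class. This proves Theorem D. ∎

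### 6.4. Consequences

Twisting by the marked points identifies $\operatorname{Pic}^d$ with $\operatorname{Pic}^g$. Taking $\Phi$ to be an indicator function gives every locus defined by finitely many conditions on the numbers $h^0(L(ap_1-bp_2))$.

The two-pointed varieties of linear series are Zariski locally trivial over the rank strata. They are obtained by taking $\Phi$ to be the $\chi_y$-genus of the fibre.

With one marked point, $f$ depends only on the set $\{k:w(k)\ge1\}$. This set has the form $\{i-\mu_i:i\ge1\}$ for a partition $\mu$, and $\mathsf G$ adds boxes at rate $1$ and removes them at rate $q$. Expanding $\mathsf G^g$ gives the following sum over oscillating tableaux with pauses.

**Corollary 6.1.** *Let $W^{\mathbf a}_d$ be a one-pointed Brill–Noether variety of a general pointed curve of genus $g$, with associated partition $\lambda$ as in [ACT, §7]. Then*
$$\chi_y(W_d^{\mathbf a})=\sum_{\varnothing=\mu^0,\ \mu^1,\ \dots,\ \mu^g\supseteq\lambda}(-1)^{g-|\mu^g|}\prod_{j=1}^g\operatorname{wt}(\mu^{j-1},\mu^j).$$
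*Each step adds a box (weight $1$), removes a box (weight $q$), or leaves the shape $\mu$ unchanged (weight $a+qb$, where $\mu$ has $a$ addable and $b$ removable boxes).*

For $W^0_2$ this gives $1+4q+q^2$ in genus 3 and $3+9q+3q^2$ in genus 4. Both values agree with the surface formula of [ACT].
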